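\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}{\boldsymbol}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}

\title{Multiple harmonic sums modulo primes on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

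\begin{document}

\begin{abstract}
For a prime $p$, consider the point whose coordinates are the multiple harmonic
sums $\zeta_{p-1}(\bb{k})$ modulo $p$ of weight at most $w$. We prove that the
primes for which this point lies on a given algebraic variety of dimension $s$
and degree $\delta$ have upper density $O(w(s+1)^2\delta\,2^{-w/2})$.
We prove a similar bound in bounded depth, and in particular for Bernoulli
numbers. A sharper bound for linear varieties shows that the finite multiple
zeta values of weight at most $w$ span a $\Q$-vector space of dimension greater
than $2^{w/3}/(28w^{2/3})$.
\end{abstract}

\maketitle

\section{Introduction}
Let $p\geq5$ be a prime. By Wolstenholme's theorem, the $(p-1)$-st harmonic
number is divisible by $p^2$, and Glaisher found the next digit:
\[
\sum_{n=1}^{p-1}\frac1n\equiv-\frac{B_{p-3}}{3}\,p^2\pmod{p^3}.
\]
Here $B_n$ is the $n$-th Bernoulli number. Congruences of this kind exist for
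nested sums as well. For an index $\bb{k}=(k_1,\dots,k_r)$, that is, a finite
sequence of positive integers, put $\wt(\bb{k}):=k_1+\cdots+k_r$,
$\dep(\bb{k}):=r$ and
\[
\zeta_N(\bb{k}):=\sum_{0<n_1<\cdots<n_r\leq N}\frac{1}{n_1^{k_1}\cdots n_r^{k_r}},
\qquad \zeta_N(\varnothing):=1.
\]
Hoffman \cite{H} and Zhao \cite{Z} studied these sums for $N=p-1$. For example,
if $k=k_1+k_2<p-1$, then
\begin{equation}\label{eq:depth2}
\zeta_{p-1}(k)\equiv0,\qquad
\zeta_{p-1}(k_1,k_2)\equiv(-1)^{k_2}\binom{k}{k_1}\frac{B_{p-k}}{k}\pmod p.
\end{equation}
Kaneko and Zagier \cite{KZ} collected the residues into the finite multiple
zeta values
\[
\zeta_{\calA}(\bb{k}):=(\zeta_{p-1}(\bb{k})\bmod p)_p\in
\calA:=\Bigl(\prod_p\F_p\Bigr)\Big/\Bigl(\bigoplus_p\F_p\Bigr).
\]

Much is known about the relations among these values. Many of them come from
identities between finite sums, such as Hoffman's identity \cite{H} and its
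Ohno-type generalization by Seki and Yamamoto \cite{SY}. Zagier conjectured that
the values of weight $k\geq3$ span a $\Q$-vector space of dimension $d_{k-3}$,
where $\sum_kd_kt^k=1/(1-t^2-t^3)$, so that $d_k$ grows like $(1.3247\ldots)^k$.
The upper bound is known; see the recent paper of Seki \cite{S}.
The Kaneko--Zagier conjecture identifies the whole algebra of finite multiple
zeta values with the algebra of real multiple zeta values modulo $\zeta(2)$,
which is expected to be a polynomial ring with exponentially many generators up
to a given weight.

Far less is known about the absence of relations. The existence of a non-zero
value of positive weight was open until Matsusaka \cite{M} proved that one of
$\zeta_{\calA}(1,2)$ and $\zeta_{\calA}(1,4)$ is non-zero. Bachmann \cite{Ba}
then proved $\zeta_{\calA}(1,2)\neq0$, and it is shown in \cite{Q} that
$p\nmid B_{p-3}$ for more than one quarter of the primes. To our knowledge, it
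has not been shown in the literature that the finite multiple zeta values span a
space of infinite dimension. The conjectures above lead to a more general
question: how small can an algebraic variety be if it contains the point
$(\zeta_{p-1}(\bb{k})\bmod p)_{\wt(\bb{k})\leq w}$ for many primes $p$?

In this article, we show that a variety which does so for a fixed positive
proportion of the primes has exponentially large dimension or exponentially
large degree (Theorem \ref{MT1}). For linear varieties we prove a sharper result
(Theorem \ref{MT2}). It gives a lower bound for the dimension with growth rate
$2^{1/3}=1.2599\ldots$, to be compared with Zagier's $1.3247\ldots$.
These results fall short of the conjectures. Since varieties of very large
degree are not excluded, they do not show that any single value is
transcendental.

Our starting point is Matsusaka's observation that certain large matrices of
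multiple harmonic sums have rank at most $p$ modulo $p$. He assumes that the
values of small weight vanish, and deduces the non-singularity of his matrices
from a finite computation. We keep the values as indeterminates and prove that a
related matrix has full rank at \emph{every} point in characteristic zero
(Theorem \ref{thm:rank0}). That proof is modeled on Shidlovskii's lemma
\cite{Sh}, which also underlies Fischler's work on odd zeta values \cite{F}.
We then intersect the variety repeatedly with the maximal minors, keeping track
of multiplicities at all primes at once. This step is in the spirit of the
criteria for algebraic independence of Philippon \cite{P} and of Laurent and
Roy \cite{LR}.

\section{Main Results}
\subsection{Algebraic varieties}
Let $\calI(w,r)$ be the set of indices of weight at most $w$ and depth at most
$r$, including $\varnothing$. It has $\sum_{j\leq r}\binom wj$ elements.
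Fix integers $2\leq r\leq w$. Let $\mathbb{P}$ be the projective space over $\Z$
with coordinates $X_{\bb{k}}$ $(\bb{k}\in\calI(w,r))$, and let $\mathbb{A}$ be
its affine part $X_\varnothing=1$. For a prime $p$, put
\[
\xi_p:=(\zeta_{p-1}(\bb{k})\bmod p)_{\bb{k}\in\calI(w,r)}\in\mathbb{A}(\F_p).
\]
By a variety we mean a reduced closed subscheme of an affine space over $\Q$
which is irreducible over $\Q$. For a variety $Y\subset\mathbb{A}_\Q$, let
$\overline{Y}$ be its Zariski closure in $\mathbb{P}$. We write $\deg Y$ for the
degree of $\overline{Y}_\Q$ and $h(Y)$ for the Faltings height of $\overline{Y}$
(see \S\ref{subsec:aux}), and we set
\[
\calP(Y):=\{p\mid \xi_p\in\overline{Y}(\F_p)\}.
\]
Finally, put
\[
\nu:=\#\calI(\lfloor w/2\rfloor,\lfloor r/2\rfloor),\qquad
\tau:=\min\{w,\ r+\log w\}.
\]
For $r=w$ we have $\nu=2^{\lfloor w/2\rfloor}$ and $\tau=w$.

\begin{theorem}\label{MT1}
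There is a constant $T_0$, depending only on $w$, with the following property.
For every variety $Y\subset\mathbb{A}_\Q$ of dimension $s$ and degree $\delta$,
and every $T\geq T_0$, we have
\[
\sum_{p\in\calP(Y),\ p\leq T}\log p\leq3h(Y)+10(s+1)(s+2)\delta\,\frac{\tau}{\nu}\,T.
\]
In particular, the upper density of $\calP(Y)$ in the set of primes is at most
\[
10(s+1)(s+2)\delta\,\frac{\tau}{\nu}.
\]
\end{theorem}

The second assertion follows from the first by the prime number theorem.
We will prove the first in \S\ref{sec:proof1}, using a matrix constructed in
\S\ref{sec:Hankel}. The height term cannot be omitted, because the Chinese
remainder theorem gives a rational point which reduces to $\xi_p$ for all
$p\leq T$.

The case $r=2$ concerns the Bernoulli numbers $B_{p-k}$, in terms of which the
sum formulas of \cite{SY} are expressed.

\begin{corollary}\label{cor:Bernoulli}
Let $w\geq3$ be odd, and let $Y$ be a variety of dimension $s$ and degree
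$\delta$ in the affine space of dimension $(w-1)/2$. Then the primes $p$ for
which $(B_{p-3},B_{p-5},\dots,B_{p-w})$ lies on $Y$ modulo $p$ have upper
density at most
\[
20(s+1)(s+2)\delta\,\frac{2+\log w}{w+1}.
\]
\end{corollary}
\begin{proof}
Let $r=2$, so that $\nu=(w+1)/2$. By \eqref{eq:depth2}, for large $p$ the point
$\xi_p$ is the image of $(B_{p-3},\dots,B_{p-w})$ under a fixed injective linear
map defined over $\Q$. Apply Theorem \ref{MT1} to the image of $Y$.
\end{proof}

Let $\calZ_{\calA,\leq w}$ be the $\Q$-span of the $\zeta_\calA(\bb{k})$ with
$\wt(\bb{k})\leq w$. The case $r=w$ restricts the polynomial relations among
these values.

\begin{corollary}\label{cor:relations}
Let $r=w$. Let $Y_1,\dots,Y_n$ be the irreducible components of the subset of
$\mathbb{A}_\Q$ defined by all polynomial relations over $\Q$ among the
$\zeta_\calA(\bb{k})$ with $\wt(\bb{k})\leq w$. Then
\begin{equation}\label{eq:components}
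\sum_{i=1}^n(\dim Y_i+1)(\dim Y_i+2)\deg Y_i\geq\frac{2^{\lfloor w/2\rfloor}}{10w}.
\end{equation}
Moreover, some element of $\calZ_{\calA,\leq w}$ is not a root of any non-zero
polynomial over $\Q$ of degree less than $2^{\lfloor w/2\rfloor}/(20w)$.
\end{corollary}
\begin{proof}
The ideal of relations is finitely generated, so every large prime belongs to
some $\calP(Y_i)$. Hence Theorem \ref{MT1} gives \eqref{eq:components}.
For the last assertion we may assume that each $\zeta_\calA(\bb{k})$ with
$\wt(\bb{k})\leq w$ is a root of a non-zero polynomial. Then all $Y_i$ have
dimension zero. Choose a rational linear form which takes distinct values at
their $\sum_i\deg Y_i$ geometric points. A polynomial which annihilates the
corresponding element of $\calZ_{\calA,\leq w}$ vanishes at all these values.
\end{proof}

\subsection{Linear varieties}
For a linear variety, the dependence on the dimension can be improved.

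\begin{theorem}\label{MT2}
Let $r=w$, and let $Y\subset\mathbb{A}_\Q$ be an affine linear subspace of
dimension $s$. Then the upper density of $\calP(Y)$ is at most
$144\,w\,(s+1)^{3/2}\,2^{-w/2}$.
\end{theorem}

This will be proved in \S\ref{sec:proof2}. If $Y$ is defined by all linear
relations among the $\zeta_\calA(\bb{k})$, including
$\zeta_\calA(\varnothing)=1$, then $s+1=\dim_\Q\calZ_{\calA,\leq w}$ and
$\calP(Y)$ has density one. Since $144^{2/3}<28$, we obtain:

\begin{corollary}\label{cor:dimension}
For every $w\geq2$, we have
\[
\dim_\Q\calZ_{\calA,\leq w}>\frac{2^{w/3}}{28\,w^{2/3}}.
\]
In particular, $\dim_\Q\calZ_{\calA,\leq w}>d_w^{\,0.82}$ for all large $w$.
\end{corollary}

\section{A Hankel matrix}\label{sec:Hankel}
\subsection{Definition}
We identify an index $(k_1,\dots,k_j)$ with the word
$yx^{k_1-1}\cdots yx^{k_j-1}$. Thus all our words are empty or begin with $y$,
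the weight is the length, and $\calI(w,r)$ is stable under deleting the last
letter. The shuffle product is denoted by $\sh$. Every symbol indexed by a word
is extended linearly to combinations of words.

\begin{definition}
For $a\in\calI(w,r)$ and $n\geq0$, we define linear forms $f_a(n)$ in the
coordinates $X=(X_{\bb{k}})$ by $f_a(0):=X_a$ and, for $n\geq1$,
\begin{equation}\label{eq:recursion}
f_\varnothing(n):=0,\qquad
f_{ax}(n):=-\frac1n\sum_{m=0}^{n-1}f_a(m),\qquad
f_{ay}(n):=\frac{X_a-f_a(n)}{n}.
\end{equation}
Let $U=\calI(w_1,r_1)$ and $V=\calI(w_2,r_2)$ with $w_1+w_2\leq w$ and
$r_1+r_2\leq r$, and let $N,N'$ be positive integers. We define the matrix
\[
\calH(X):=\bigl(f_{u\sh v}(i+j+1)\bigr),
\]
whose rows are indexed by $(u,i)$ with $u\in U$, $0\leq i<N$, and whose columns
are indexed by $(v,j)$ with $v\in V$, $0\leq j<N'$.
\end{definition}

In terms of $F_a:=\sum_{n\geq0}f_a(n)t^n$, the recursion reads
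\begin{equation}\label{eq:ODE}
F_\varnothing=X_\varnothing,\qquad
F_{ax}'=-\frac{F_a}{1-t},\qquad
F_{ay}'=-\frac{F_a}{t}+\frac{X_a}{t(1-t)}.
\end{equation}
For example, $F_y=X_y-X_\varnothing\log(1-t)$.

\begin{remark}
If $X_\varnothing=1$ and all other coordinates vanish, then for
$a\neq\varnothing$ the series $F_a$ is, up to sign, the multiple polylogarithm
attached to the Hoffman dual of $a$. The congruence \eqref{eq:Taylor} below is a
form of the duality for finite multiple polylogarithms of Sakugawa and Seki
\cite{SS}, which is also used in \cite{M}.
\end{remark}

\begin{lemma}\label{lem:size}
The absolute values of the coefficients of $f_a(n)$ have sum at most $r+1$.
There are positive integers $\Delta_n$, with no prime factor greater than $n$,
such that $\Delta_nf_a(m)$ has integer coefficients for all $a\in\calI(w,r)$ and
$m\leq n$, and
\[
\log\Delta_n\leq(\tau+o(1))n\qquad(n\to\infty).
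\]
\end{lemma}
\begin{proof}
By induction using \eqref{eq:recursion}, the sum in question is at most
$\dep(a)+1$. The same induction shows that, for $a\neq\varnothing$ and $m\geq1$,
the form $f_a(m)$ is a sum of terms $\pm X_{a'}/(n_1\cdots n_j)$, where
$j\leq\wt(a)$ and $0<n_1\leq\cdots\leq n_j=m$, and where $n_i=n_{i+1}$ holds for
at most $\dep(a)-1$ values of $i$.

Let $m\leq n$. A prime $\ell\leq\sqrt n$ divides $n_1\cdots n_j$ at most
$w\log n/\log\ell$ times, and these primes contribute $o(n)$ to the logarithm of
the least common denominator. A prime $\ell$ with $\sqrt n<\ell\leq n$ divides
$n_1\cdots n_j$ at most $w$ times, and also at most
$\min\{w,\lfloor n/\ell\rfloor\}+r-1$ times. By the prime number theorem,
\[
\sum_{\ell\leq n}\min\{w,\lfloor n/\ell\rfloor\}\log\ell
=\sum_{i=1}^w\sum_{\ell\leq n/i}\log\ell\leq(1+\log w+o(1))n,
\]
and the assertion follows.
\end{proof}

\subsection{The rank modulo $p$}
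The following is the analog for our matrix of the rank bound in \cite[\S2]{M}.

\begin{proposition}\label{prop:rankp}
If $p\geq N+N'$ is a prime, then $\calH(\xi_p)$ has rank at most $p$ over $\F_p$.
\end{proposition}
\begin{proof}
For $a=(k_1,\dots,k_j)$, define $L_a\in\F_p[z]$ by
\[
L_a(z):=\sum_{0<n_1<\cdots<n_j<p}\frac{z^{n_j}}{n_1^{k_1}\cdots n_j^{k_j}},
\qquad L_\varnothing(z):=1.
\]
Then $L_a(1)=\zeta_{p-1}(a)$, and termwise differentiation gives
\[
zL_{ax}'(z)=L_a(z),\qquad(1-z)L_{ay}'(z)=L_a(z)-\zeta_{p-1}(a)z^{p-1}.
\]
Put $z=1-t$. Since $(1-t)^{p-1}=1+t+\cdots+t^{p-1}$ in $\F_p[t]$, the
coefficients of $L_a(1-t)$ satisfy \eqref{eq:recursion} with $X=\xi_p$ for
$n<p$. Hence
\begin{equation}\label{eq:Taylor}
f_a(n)|_{X=\xi_p}=[t^n]L_a(1-t)\qquad(0\leq n<p),
\end{equation}
where $[t^n]$ extracts the coefficient of $t^n$. For $0\leq m,n<p$, we have
\[
[t^n](1-t)^m=(-1)^n\binom mn\equiv\binom{p-1-m+n}{n}
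=[z^{p-1}]\frac{z^m}{(1-z)^{n+1}}\pmod p.
\]
So the right hand side of \eqref{eq:Taylor} equals
$[z^{p-1}]\,L_a(z)/(1-z)^{n+1}$. The polynomials $L_a$ are truncated multiple
polylogarithms, and therefore $L_{u\sh v}\equiv L_uL_v\pmod{z^p}$. Thus the
entries of $\calH(\xi_p)$ are
\[
[z^{p-1}]\left(\frac{L_u(z)}{(1-z)^{i+1}}\cdot\frac{L_v(z)}{(1-z)^{j+1}}\right).
\]
These are values of a bilinear form on the $p$-dimensional space
$\F_p[z]/(z^p)$.
\end{proof}

\subsection{The rank in characteristic zero}
Let $K$ be a field of characteristic zero.

\begin{theorem}\label{thm:rank0}
Let $X^{(1)},\dots,X^{(b)}\in K^{\calI(w,r)}$ satisfy $X^{(1)}_\varnothing=1$
and $X^{(c)}_\varnothing=0$ for $c\geq2$. Assume that
\begin{equation}\label{eq:condition}
(\#V-1)N'>(b\,\#U+1)N+(b\,\#U+\#V)^2.
\end{equation}
Consider a non-trivial $K$-linear relation among the rows of
$\calH(X^{(1)}),\dots,\calH(X^{(b)})$, in which the row $(u,i)$ of
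$\calH(X^{(c)})$ has coefficient $\alpha_{c,u,i}$. Let $l$ be the largest weight
of a word $u$ for which some $\alpha_{c,u,i}$ is non-zero. Then
$\alpha_{1,u,i}=0$ whenever $\wt(u)=l$.

In particular, if \eqref{eq:condition} holds with $b=1$, then the rows of
$\calH(X)$ are linearly independent at every point $X\in\mathbb{A}(K)$.
\end{theorem}

Let $\partial_x$ (resp.\ $\partial_y$) delete the last letter of a word if it is
$x$ (resp.\ $y$), and send the word to $0$ otherwise. On $K(t)$-linear
combinations of words, we define a connection by
\[
\nabla:=\frac{d}{dt}-\frac{\partial_x}{1-t}-\frac{\partial_y}{t}.
\]
It is a derivation for $\sh$, because $\partial_x$ and $\partial_y$ are.
Let $\calV$ be the $K(t)$-vector space with basis $V$, and let $\calU$ be the
direct sum of $b$ copies of the $K(t)$-vector space with basis $U$.
Both carry the connection $\nabla$. We say that
$P=(P^{(1)},\dots,P^{(b)})\in\calU$ has \emph{type $l$} if no word of weight
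greater than $l$ occurs in $P$ and some word of weight $l$ occurs in $P^{(1)}$.

\begin{lemma}\label{lem:descent}
Suppose that a $\nabla$-stable $K(t)$-subspace of $\calU$ contains an element of
type $l$. Then, for every $0\leq l'\leq l$, it contains an element of type $l'$
in which all words of weight $l'$ have constant coefficients. The same holds for
$\calV$, regarded as having a single component.
\end{lemma}
\begin{proof}
Take the elements of the subspace in which no word of weight greater than $l$
occurs. Their parts of weight $l$ form a $K(t)$-vector space which is stable
under $d/dt$. Its reduced echelon basis consists of constant vectors, since the
derivative of a basis vector belongs to the space and vanishes at all pivots.
One of these vectors has non-zero first component. It is the top part of an
element $P$ as required for $l'=l$.

Let $l\geq1$. Then no word of weight greater than $l-1$ occurs in $\nabla P$.
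Choose a word $a$ of weight $l-1$ such that the coefficients
$\kappa_x,\kappa_y\in K$ of $ax$ and $ay$ in $P^{(1)}$ are not both zero, and
let $g$ be the coefficient of $a$. The coefficient of $a$ in $\nabla P^{(1)}$ is
$g'-\kappa_x/(1-t)-\kappa_y/t$, which has a non-zero residue. Thus $\nabla P$
has type $l-1$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank0}]
Let $F_a^{(c)}\in K[[t]]$ be the value of $F_a$ at $X^{(c)}$. For $P\in\calU$
and $v\in\calV$, put
\[
F(P,v):=\sum_{c=1}^bF^{(c)}_{P^{(c)}\sh v}\in K((t)),\qquad
\beta(P,v):=\frac{1}{t(1-t)}\sum_{c=1}^bX^{(c)}_{\partial_y(P^{(c)}\sh v)}\in K(t).
\]
Both are $K(t)$-bilinear, and \eqref{eq:ODE} gives
\[
F(P,v)'=F(\nabla P,v)+F(P,\nabla v)+\beta(P,v).
\]
Let $\calV^*$ be the dual of $\calV$ over $K(t)$. We define a connection on
$\calU\oplus\calV^*$ by
\[
\nabla(P,Q):=\bigl(\nabla P,\ v\mapsto Q(v)'-Q(\nabla v)-\beta(P,v)\bigr).
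\]
For $\gamma=(P,Q)$, define the remainder $R_\gamma(v):=F(P,v)-Q(v)$. Then
\begin{equation}\label{eq:horizontal}
R_\gamma(v)'=R_{\nabla\gamma}(v)+R_\gamma(\nabla v).
\end{equation}

Suppose that the conclusion fails. Then the element $P$ given by
\[
P^{(c)}:=\sum_{u,i}\alpha_{c,u,i}\,t^{N-1-i}u
\]
has type $l$. The relation among the rows says that $[t^{N+j}]F(P,v)=0$ for
$v\in V$ and $0\leq j<N'$. Define $Q\in\calV^*$ by letting $Q(v)$, for $v\in V$,
be the part of $F(P,v)$ of degree less than $N$. For $\gamma:=(P,Q)$, we obtain
\begin{equation}\label{eq:order}
R_\gamma(v)\in t^{N+N'}K[[t]]\qquad(v\in V).
\end{equation}
Let $E$ be the smallest $\nabla$-stable $K(t)$-subspace of $\calU\oplus\calV^*$
containing $\gamma$. We claim that
\begin{equation}\label{eq:claim}
E\supset\{(0,Q_1)\mid Q_1\in\calV^*,\ Q_1(\varnothing)=0\}.
\end{equation}

Apply Lemma \ref{lem:descent} to the image of $E$ in $\calU$. It gives
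$\gamma_0=(P_0,Q_0)\in E$ with
$P_0=(\kappa_1\varnothing,\dots,\kappa_b\varnothing)$, where $\kappa_c\in K$ and
$\kappa_1\neq0$. Then $\nabla\gamma_0\in E\cap\calV^*$. Let
$\calV_0\subset\calV$ be the annihilator of $E\cap\calV^*$. It is
$\nabla$-stable, and by \eqref{eq:horizontal} we have
$R_{\gamma_0}(v)'=R_{\gamma_0}(\nabla v)$ for $v\in\calV_0$.
Assume that $\calV_0\not\subset K(t)\varnothing$. Since $y$ is the only word of
weight one, Lemma \ref{lem:descent} shows that $\calV_0$ contains $\varnothing$
and $y$. Hence $R_{\gamma_0}(\varnothing)$ is a constant $\kappa$, and
$R_{\gamma_0}(y)'=-\kappa/t$. The derivative of a Laurent series has no residue,
so $\kappa=0$ and $R_{\gamma_0}(y)$ is constant. This is impossible, because
$R_{\gamma_0}(y)$ differs from $-\kappa_1\log(1-t)$ by a rational function.
Thus $\calV_0\subset K(t)\varnothing$, which proves \eqref{eq:claim}.

Put $\rho:=\dim E$, $\lambda:=\#V-1$ and $\theta:=t(1-t)\nabla$. Then
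$\gamma,\theta\gamma,\dots,\theta^{\rho-1}\gamma$ form a basis of $E$.
As coordinates of a pair $(P_1,Q_1)$ we use the coefficients of $P_1$ and the
values $Q_1(v)$ for $v\in V$. The coordinates of $\theta^j\gamma$ are
polynomials of degree less than $N+j$. By \eqref{eq:horizontal}, every
$\theta^j\gamma$ satisfies \eqref{eq:order}.

By \eqref{eq:claim}, the map $(P_1,Q_1)\mapsto(P_1,Q_1(\varnothing))$ has rank
$\rho-\lambda$ on $E$. In particular, $\rho-\lambda\leq b\,\#U+1$. Choose
$\rho-\lambda$ of its coordinates which are linearly independent on $E$.
Together with the $\lambda$ coordinates $Q_1(v)$, $v\in V\setminus\{\varnothing\}$,
they form a basis of the dual of $E$. Evaluating them at the $\theta^j\gamma$,
we obtain a square matrix whose determinant is a non-zero polynomial of degree
at most $\rho N+\rho^2$.

On $E$, each functional $F(P_1,v)$ is a $K((t))$-linear combination of the
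$\rho-\lambda$ chosen coordinates. Hence the determinant is unchanged if each of
the $\lambda$ coordinates $Q_1(v)$ is replaced by
$Q_1(v)-F(P_1,v)=-R_{(P_1,Q_1)}(v)$. By \eqref{eq:order}, the determinant is
therefore divisible by $t^{\lambda(N+N')}$. It follows that
\[
\lambda N'\leq(\rho-\lambda)N+\rho^2\leq(b\,\#U+1)N+(b\,\#U+\#V)^2,
\]
contrary to \eqref{eq:condition}.
\end{proof}

\section{The proof of Theorem \ref{MT1}}\label{sec:proof1}
\subsection{Auxiliary facts}\label{subsec:aux}
An integral closed subscheme $Z\subset\mathbb{P}$ is called horizontal if it is
flat over $\Z$. Otherwise it lies in the fiber over one prime $p$ and is called
vertical. We write $\deg Z$ for the degree of $Z_\Q$ in the first case, and for
the degree over $\F_p$ in the second. The Faltings height $h$ is the height of
cycles attached to $\mathcal{O}(1)$ with the Fubini--Study metric. For a
polynomial $g$, let $\|g\|$ be the sum of the absolute values of its
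coefficients.

\begin{proposition}[{\cite[\S\S3.1--3.2]{BGS}}]\label{Aux-1}
The height is additive on cycles of a given dimension and non-negative on
effective cycles. If $Z$ is vertical over $p$, then $h(Z)=\deg Z\cdot\log p$.
If $Z$ is horizontal and $g$ is a homogeneous polynomial over $\Z$ of degree $M$
which does not vanish identically on $Z$, then
\[
h(Z\cdot\mathrm{div}\,g)\leq Mh(Z)+\deg Z\cdot\log\|g\|.
\]
\end{proposition}

Let $\mathfrak{m}_p$ be the maximal ideal of the point $\xi_p$ in the coordinate
ring of $\mathbb{A}$. Note that it contains $p$. Let $e_p(Z)$ be the
Hilbert--Samuel multiplicity of the local ring of $Z$ at $\xi_p$ if
$\xi_p\in Z$, and $0$ otherwise. We extend $e_p$ additively to cycles.

\begin{proposition}[{\cite[Theorems 14.7, 14.9]{Ma}, \cite[\S12.4]{Fu}}]\label{Aux-2}
Let $Z$ be horizontal and let $g$ be as in Proposition \ref{Aux-1}. If
$g|_{X_\varnothing=1}\in\mathfrak{m}_p^{\,n}$, then
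$e_p(Z\cdot\mathrm{div}\,g)\geq n\,e_p(Z)$. If $Z$ is vertical over $p$, then
$e_p(Z)\leq\deg Z$.
\end{proposition}

\subsection{Intersection with the maximal minors}
\begin{lemma}\label{lem:Bezout}
Let $M$ be a positive integer, $\eta\geq0$, and $S$ a finite set of primes not
exceeding $M$. Let $\mathcal{G}$ be a set of homogeneous polynomials over $\Z$
of degree $M$ with no common zero in $\mathbb{A}(\mathbb{C})$. Assume that every
$g\in\mathcal{G}$ satisfies
\[
\|g\|\leq\exp(\eta M),\qquad
g|_{X_\varnothing=1}\in\mathfrak{m}_p^{M-p}\quad(p\in S).
\]
Then, for every horizontal $Z$ with $\dim Z_\Q=s$, we have
\[
\sum_{p\in S}\Bigl(1-\frac pM\Bigr)^{s+1}e_p(Z)\log p\leq h(Z)+(s+1)\eta\deg Z.
\]
\end{lemma}
\begin{proof}
We use induction on $s$. If $X_\varnothing$ vanishes on $Z$, then all $e_p(Z)$
are zero and there is nothing to prove. Otherwise some $g\in\mathcal{G}$ does
not vanish identically on $Z$. Write
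\[
Z\cdot\mathrm{div}\,g=\sum_in_iZ_i+\sum_jm_jW_j,
\]
where the $Z_i$ are horizontal and the $W_j$ are vertical. If $s=0$, there is no
$Z_i$. If $s>0$, then $\dim(Z_i)_\Q=s-1$ and $\sum_in_i\deg Z_i=M\deg Z$.
Put $\mu_p:=1-p/M\in[0,1]$. Proposition \ref{Aux-2} gives
\[
M\mu_pe_p(Z)\leq\sum_in_ie_p(Z_i)+\sum_jm_je_p(W_j).
\]
Multiply this by $\mu_p^s\log p$ and sum over $p\in S$. We apply the induction
hypothesis to each $Z_i$. For each $W_j$, we have
$\sum_pe_p(W_j)\log p\leq h(W_j)$ by Propositions \ref{Aux-1} and \ref{Aux-2}.
Thus
\begin{align*}
M\sum_{p\in S}\mu_p^{s+1}e_p(Z)\log p
&\leq h(Z\cdot\mathrm{div}\,g)+s\eta M\deg Z\\
&\leq Mh(Z)+(s+1)\eta M\deg Z.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Note that $\tau\geq2$. If $\nu\leq3$, the assertion follows from the prime
number theorem, so let $\nu\geq4$. Take
\[
U=V=\calI(\lfloor w/2\rfloor,\lfloor r/2\rfloor),\qquad
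N=\Bigl\lceil\frac{(s+2)T}{\nu}\Bigr\rceil,\qquad N'=2N.
\]
The matrix $\calH(X)$ has $M:=\nu N\geq(s+2)T$ rows. Below, all error terms and
all conditions that $T$ be large depend only on $w$ and $r$, and there are only
finitely many $r$ for each $w$.

Let $\mathcal{G}$ be the set of non-zero $M\times M$ minors of
$\Delta_{3N}\calH(X)$. Since $2(\nu-1)>\nu+1$, the condition
\eqref{eq:condition} holds with $b=1$ for large $T$. By Theorem \ref{thm:rank0},
$\mathcal{G}$ has no common zero in $\mathbb{A}(\mathbb{C})$. A shuffle
$u\sh v$ is a sum of at most $2^w$ words. By Lemma \ref{lem:size}, the elements
of $\mathcal{G}$ therefore have integer coefficients and satisfy
$\|g\|\leq\exp(\eta M)$ with
\[
\eta:=\log\bigl(2^w(r+1)M\Delta_{3N}\bigr)\leq(3\tau+o(1))N.
\]

Let $S$ be the set of $p\in\calP(Y)$ with $3N<p\leq T$. For $p\in S$, the matrix
$\Delta_{3N}\calH(X)$ has rank at most $p$ modulo $\mathfrak{m}_p$, by
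Proposition \ref{prop:rankp}. After unimodular row operations over $\Z$, it thus
has $M-p$ rows with all entries in $\mathfrak{m}_p$. Hence every maximal minor
belongs to $\mathfrak{m}_p^{M-p}$.

We apply Lemma \ref{lem:Bezout} to $Z=\overline{Y}$. For $p\in S$, we have
$e_p(\overline{Y})\geq1$ and
\[
\Bigl(1-\frac pM\Bigr)^{s+1}\geq\Bigl(1-\frac1{s+2}\Bigr)^{s+1}>\frac{1}{2.72}.
\]
Adding the contribution of the primes $p\leq3N$, we obtain
\begin{align*}
\sum_{p\in\calP(Y),\ p\leq T}\log p
&\leq(3+o(1))N+2.72\bigl(h(Y)+(s+1)\eta\delta\bigr)\\
&\leq3h(Y)+(s+1)\delta\,(3+8.16\,\tau+o(1))N.
\end{align*}
Since $3+8.16\,\tau\leq9.66\,\tau$ and $N=(1+o(1))(s+2)T/\nu$, this proves the
theorem.
\end{proof}

\section{The proof of Theorem \ref{MT2}}\label{sec:proof2}
Put $b:=s+1$. We may assume $16b\leq2^w$, since otherwise the bound exceeds one.
Let $w_1\geq1$ be the largest integer such that $4^{w_1+1}b\leq2^w$, and take
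\[
U=\calI(w_1,w_1),\qquad V=\calI(w-w_1,w-w_1),\qquad N'=N.
\]
With $n:=\#U=2^{w_1}$, we have
\begin{equation}\label{eq:n}
n>\frac14\sqrt{2^w/b},\qquad\#V\geq4bn.
\end{equation}
Hence \eqref{eq:condition} holds for large $N$. We keep $w$ and $Y$ fixed and
let $N\to\infty$.

Choose $X^{(1)}\in Y(\Q)$ and a basis $X^{(2)},\dots,X^{(b)}$ of the vector
space $Y(\Q)-X^{(1)}$. Let $\kappa$ be a common denominator of their
coordinates. For every large $p\in\calP(Y)$, there are integers $a_2,\dots,a_b$,
depending on $p$, such that
\begin{equation}\label{eq:xi}
\xi_p\equiv X^{(1)}+a_2X^{(2)}+\cdots+a_bX^{(b)}\pmod p.
\end{equation}
Consider the rows of the $b$ integer matrices $\kappa\Delta_{2N}\calH(X^{(c)})$,
indexed by $(c,u,i)$. We call $(1,u,i)$ a top row if $\wt(u)=w_1$. There are
$nN/2$ top rows. By Theorem \ref{thm:rank0}, they are linearly independent
modulo the $\Q$-span $W$ of all the other rows.

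Select a basis of $W$ among the other rows and adjoin the top rows. The
resulting matrix has full row rank and at most $bnN$ rows. Let $\Theta$ be a
non-zero maximal minor. By Lemma \ref{lem:size} with $\tau=w$,
\begin{equation}\label{eq:upper}
\log|\Theta|\leq bnN\cdot(2w+o(1))N.
\end{equation}

Let $\Lambda$ be the lattice of integer vectors in $W$. If we replace the
selected basis of $W$ by a basis of $\Lambda$, then $\Theta$ is replaced by a
divisor $\Theta'$ of $\Theta$. Adding elements of $\Lambda$ to the top rows does
not change $\Theta'$. Let $p\in\calP(Y)$ and $p>2N$. We add $a_c$ times the row
$(c,u,i)$ to each top row $(1,u,i)$, for $2\leq c\leq b$. By \eqref{eq:xi}, the
top rows then reduce modulo $p$ to rows of $\kappa\Delta_{2N}\calH(\xi_p)$, so
they have rank at most $p$ by Proposition \ref{prop:rankp}. If also
$p\leq nN/4$, it follows that $p$ divides $\Theta'$, and hence $\Theta$, at
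least $nN/2-p\geq nN/4$ times.

Comparing with \eqref{eq:upper} and adding the primes $p\leq2N$, we get
\[
\sum_{p\in\calP(Y),\ p\leq nN/4}\log p\leq(2+8bw+o(1))N\leq(9bw+o(1))N.
\]
Therefore the upper density of $\calP(Y)$ is at most $36bw/n$. By \eqref{eq:n},
this is less than $144\,w\,b^{3/2}\,2^{-w/2}$.\qed

\end{document}
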